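\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[The Gaussian Constant on Percolation Clusters]{Random Walk on Percolation Clusters:\\ The Gaussian Constant up to the Ballistic Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat kernel $q_t(0,x)$ of simple random walk on the supercritical percolation cluster of $\Z^d$, $d\ge2$, between the diffusive and the ballistic scale. We prove that, almost surely, it has Gaussian decay with exactly the variance of the invariance principle, for all $|x|$ up to a small multiple of $t$. The correction to the exponent has order $|x|^4/t^3$, up to a logarithm of $t/|x|$ and a lower-order term. This gives the optimal constant in Barlow's Gaussian bounds, a quenched moderate deviation principle at every intermediate scale, and the behavior of the quenched large deviation rate function at its minimum. The proof adapts the relative error estimates that Morfe and Wagner introduced for diffuse interface energies.
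\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the continuous-time simple random walk $X$ on the infinite cluster $\CC$ of supercritical bond percolation. We study its heat kernel
\[
q_t(x,y)=\frac{P_x(X_t=y)}{m(y)}
\]
in the regime $\sqrt t\ll|x-y|\ll t$. Here $m(y)$ is the number of open edges at $y$, and $P_x$ is the law of the walk in a fixed configuration.

Both ends of this regime have been studied. For $|x|\sim\sqrt t$ there is a local limit theorem \cite{BH}, with a deterministic variance $\sigma^2$. For $|x|\sim t$ the discrete-time walk obeys a large deviation principle \cite{Ku,Mo,BMO}, whose rate function is not explicit. In between, Barlow \cite{Ba} proved Gaussian upper and lower bounds, but with two different, unspecified constants in the exponent.

A walk that reaches $x$ at time $t$ has mean speed $\lambda=|x|/t$. Drift and diffusion then balance at the mesoscopic length $1/\lambda$. This length is large, so homogenization suggests that
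\begin{equation}\label{E:guess}
q_t(0,x)\approx t^{-d/2}\exp\Big(-\frac{|x|^2}{2\sigma^2t}\Big).
\end{equation}
The difficulty is that an unlikely displacement may be achieved by steering through an unusual part of the cluster. If $\lambda$ tends to zero slowly, the walk can reach many regions of size $1/\lambda$ that look nothing like the homogenized medium. In periodic media, where there are no such regions, \eqref{E:guess} was established by Norris \cite{No} and Owhadi \cite{Ow}. On percolation clusters, the best estimates we know of \cite{DG} determine the kernel only for $|x|^2$ up to a small multiple of $t\log t$. Our main result proves \eqref{E:guess} in the whole regime and finds the order of the correction.

Morfe and Wagner \cite{MW1} met a similar competition between averaging and rare configurations in the study of Allen--Cahn energies. Their idea is to homogenize cube by cube, with an error that is a multiple of the energy in that cube. Such errors can be summed however many cubes there are. The total is governed by the worst cube, which a union bound then controls. We apply this scheme to the Dirichlet form of the walk, twisted by an exponential weight. It proves \eqref{E:guess} for $\lambda$ below a negative power of $\log t$. For larger $\lambda$ the union bound fails, and we show that the atypical cubes are too sparse to help the walk.

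\subsection{Assumptions}\label{S:assumptions}
Fix $d\ge2$ and $p\in(p_c(d),1]$. Under $\PP$, the edges of $\Z^d$ are open independently with probability $p$. We write $x\sim y$ if $x$ and $y$ are joined by an open edge. The walk jumps at rate one to a uniformly chosen $y\sim x$, and it stays put at an isolated site. The constants $c,C>0$ depend only on $d$ and $p$.

We use three published results. They hold with some $\alpha=\alpha(d,p)\in(0,1]$.

\begin{enumerate}
\item[(I1)] \emph{Finite clusters} \cite[Theorems 8.18 and 8.21]{Gr}. The probability that the cluster of $0$ is finite and has diameter at least $n$ is at most $Ce^{-cn}$.

\item[(I2)] \emph{Gaussian bounds} \cite[Theorem 1 and the tail estimate following it]{Ba}. There are random variables $S_x\ge1$ with $\PP(x\in\CC,\ S_x>n)\le Ce^{-cn^\alpha}$ such that, for $x,y\in\CC$ and $t\ge\max\{S_x,|x-y|_1\}$,
\[
c\,t^{-d/2}e^{-C|x-y|^2/t}\le q_t(x,y)\le C\,t^{-d/2}e^{-c|x-y|^2/t}.
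\]
We take the least admissible $S_x$, so that the field $(S_x)$ is stationary.

\item[(I3)] \emph{Corrector} \cite{BB,MP}, \cite[Theorem 1]{Da}. There is a map $\psi(x)=x+\phi(x)$ from $\CC$ to $\R^d$, defined up to an additive constant and with stationary increments, such that $\sum_{y\sim x}(\psi(y)-\psi(x))=0$ on $\CC$. For all $x,y\in\Z^d$ and $u\geq1$,
\[
\PP\big(x,y\in\CC,\ |\phi(x)-\phi(y)|>u\log^{1/2}(2+|x-y|)\big)\le Ce^{-cu^\alpha}.
\]
\end{enumerate}

The variance $\sigma^2>0$ in the invariance principle \cite{SS,BB,MP} is given by
\begin{equation}\label{E:sigma}
\EE\Big[\one_{0\in\CC}\sum_{y\sim0}(\psi(y)-\psi(0))^{\otimes2}\Big]=\sigma^2\,\EE\big[\one_{0\in\CC}\,m(0)\big]\,\mathrm{Id}.
\end{equation}

\subsection{Homogenization Regime}
We measure the error in \eqref{E:guess} by
\[
\Delta_t(x,y)=\log\big(t^{d/2}q_t(x,y)\big)+\frac{|x-y|^2}{2\sigma^2t}.
\]

\begin{theorem}\label{T:main}
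There are constants $c,C,A>0$, depending only on $d$ and $p$, and a random time $\mathcal T$, almost surely finite on $\{0\in\CC\}$, such that for all $t\ge\mathcal T$ and all $x\in\CC$ with $|x|\le ct$,
\[
c\,\frac{|x|^4}{t^3}-C\Big(1+\frac{|x|}{\sqrt t}\Big)\le\Delta_t(0,x)\le C\,\frac{|x|^4}{t^3}\log^A\frac t{|x|}+C\Big(1+\frac{|x|}{\sqrt t}\Big).
\]
\end{theorem}

For $x=0$ the quartic terms are read as zero. The lower bound shows that the power $4$ is optimal for every $p$. The logarithm involves only $t/|x|$, so the theorem is informative even when $|x|/t$ is a small constant.

The first consequence is that both exponential constants in (I2) can be taken arbitrarily close to $1/(2\sigma^2)$.

\begin{corollary}\label{C:gauss}
For every $\varepsilon>0$ there are deterministic $c_\varepsilon,C_\varepsilon>0$ such that, for $t\ge\mathcal T$ and $x\in\CC$ with $|x|\le c_\varepsilon t$,
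\[
c_\varepsilon t^{-d/2}e^{-(1+\varepsilon)|x|^2/(2\sigma^2t)}\le q_t(0,x)\le C_\varepsilon t^{-d/2}e^{-(1-\varepsilon)|x|^2/(2\sigma^2t)}.
\]
\end{corollary}

The second is a moderate deviation principle with no restriction on the intermediate scale.

\begin{corollary}\label{C:mdp}
Almost surely on $\{0\in\CC\}$, the following holds for every function $a_t$ with $a_t/\sqrt t\to\infty$ and $a_t/t\to0$. Under $P_0$, the variables $X_t/a_t$ satisfy a large deviation principle with speed $a_t^2/t$ and rate function $|v|^2/(2\sigma^2)$.
\end{corollary}

Finally, let $(Y_n)$ be the discrete-time simple random walk on $\CC$. By \cite{Ku,Mo,BMO}, almost surely on $\{0\in\CC\}$, the variables $Y_n/n$ satisfy a large deviation principle with speed $n$ and a deterministic, convex, lower semicontinuous rate function $I$. Near its minimum, this function agrees with the central limit theorem.

\begin{corollary}\label{C:rate}
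For $0<|v|\le c$,
\[
\Big|I(v)-\frac{|v|^2}{2\sigma^2}\Big|\le C|v|^4\log^A\frac1{|v|}.
\]
\end{corollary}

\subsection{Outlook: Rare Events Regime}
For diffuse interfaces, atypical cubes can change the limiting energy once the union bound fails \cite{MW2}. Theorem \ref{T:main} says that no such transition occurs for the walk on $\CC$: the leading exponent is the same for all $\lambda\to0$. Lemma \ref{L:animal} is the step that excludes it, and that step uses the independence of the edges. We do not know whether the logarithm in Theorem \ref{T:main} can be removed, and we do not claim that the term $|x|/\sqrt t$ is optimal.

\subsection{Outline of the Paper}
Section \ref{S:proof} reduces Theorem \ref{T:main} to four statements and proves the corollaries. Section \ref{S:relative} is deterministic. It proves the relative error estimate and derives heat kernel bounds in a regular box. Section \ref{S:averaging} shows that boxes are regular with high probability. Section \ref{S:rare} treats the speeds at which irregular boxes have to be taken into account.

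\subsection{Related Literature}

\subsubsection{Random Walk on Percolation Clusters}
The quenched invariance principle is due to Sidoravicius and Sznitman \cite{SS} for $d\ge4$, and to Berger and Biskup \cite{BB} and Mathieu and Piatnitski \cite{MP} in general. Armstrong and Dario \cite{AD} developed quantitative homogenization on the cluster, which led to Dario's corrector bound (I3).

The closest earlier result is that of Dario and Gu \cite{DG}. For the variable-speed walk, they bound the difference between the heat kernel and its Gaussian limit by $Ct^{-d/2-1/2+\delta}e^{-|x|^2/(Ct)}$, for any $\delta>0$. This is more precise than Theorem \ref{T:main} near the diffusive scale. The constant in the exponential is not sharp, however, which limits the range to $|x|^2\lesssim t\log t$.

\subsubsection{Sharp Gaussian Constants}
Twisting the semigroup by an exponential weight is the method of Davies \cite{Dav1,Dav2}. Correctors are used to reach the homogenized constant in the periodic theory \cite{No,Ow}, and Owhadi's work answers a conjecture of Davies there. Lower bounds obtained by changing to dynamics with a known invariant measure are standard in large deviations; see \cite{KRV,BMO} for random media. The rates that we use to realize a prescribed current are the optimal ones for the empirical flow functional of \cite{BFG}.

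\subsubsection{Relative Estimates and Sparse Defects}
The cube-by-cube relative estimate, and the separation of a deterministic step from an averaging step, come from \cite{MW1}. Our sum over dyadic scales is a form of the multiscale Poincar\'e inequality \cite{AKM}. The Feynman--Kac bound in Lemma \ref{L:additive} is familiar from hydrodynamic limits \cite{KL}. Lemma \ref{L:animal} is a variant of the greedy lattice animal estimates of \cite{CGGK}.

\subsection{Notation and Terminology}
We write $|\cdot|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $B_r=[-r,r]^d\cap\Z^d$. For a function $u$ on $\CC$ and a function $F$ on oriented open edges, let
\[
\nabla u(x,y)=u(y)-u(x),\qquad \Av F(x)=\frac1{m(x)}\sum_{y\sim x}F(x,y).
\]
The generator of $X$ is $Lu=\Av\nabla u$. With $\sum_e$ running over the unoriented edges of $\CC$, we set
\[
\langle u,v\rangle=\sum_{\CC}m\,uv,\quad \|u\|^2=\langle u,u\rangle,\quad \En(u)=\sum_e|\nabla u|^2,\quad \|\nabla u\|_1=\sum_e|\nabla u|.
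\]
The deviation of the local diffusivity from its homogenized value is the matrix field
\[
H=\Av(\nabla\psi\otimes\nabla\psi)-\sigma^2\,\mathrm{Id}.
\]
By \eqref{E:sigma}, the stationary field $mH\one_\CC$ has mean zero.

The letter $R$ always denotes a power of two, and ``$R$ large'' means $R\ge R_0(d,p)$. We put
\[
\ell=(\log R)^{A_0},\qquad K=\ell^{2d+3},\qquad A=2(2d+3)A_0,
\]
where $A_0=A_0(d,p)\ge1$ is fixed in Section \ref{S:averaging}. Thus $K^2=\log^AR$. We often use that a Poisson variable of mean at most $s$ is at least $3s$ with probability at most $e^{-s}$.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Section \ref{S:det} lists four conditions on the configuration near a site $z$. When they hold, we call the configuration \emph{$R$-regular at $z$}. Regularity implies the desired estimate for times up to $R$.

\begin{theorem}\label{T:local}
Let $R$ be large and let the configuration be $R$-regular at $z$. Let $x,y\in\CC\cap(z+B_R)$ and $r=|x-y|$. If $K^4\le t\le R$ and $r\le t/K^2$, then
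\[
c\,\frac{r^4}{t^3}-C\Big(1+\frac r{\sqrt t}\Big)\le\Delta_t(x,y)\le CK^2\frac{r^4}{t^3}+C\Big(1+\frac r{\sqrt t}\Big).
\]
\end{theorem}

\begin{prop}\label{P:regular}
For large $R$, the probability $\varepsilon_R$ that the configuration is not $R$-regular at a given site is at most $C\exp(-c\log^2R)$.
\end{prop}

These are proved in Sections \ref{S:relative} and \ref{S:averaging}. The next two theorems, proved in Section \ref{S:rare}, cover the larger speeds. Each holds almost surely on $\{0\in\CC\}$, for all $t$ beyond a random time and all $x\in\CC$ such that $\lambda=|x|/t$ satisfies
\begin{equation}\label{E:window}
t^{-1/50}<\lambda\le c_0.
\end{equation}
Here $c_0=c_0(d,p)>0$ is small.

\begin{theorem}\label{T:upper}
In the range \eqref{E:window}, $\Delta_t(0,x)\le Ct\lambda^4\log^A(1/\lambda)$.
\end{theorem}

\begin{theorem}\label{T:lower}
In the range \eqref{E:window}, $\Delta_t(0,x)\ge ct\lambda^4$.
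\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Theorems \ref{T:upper} and \ref{T:lower}, it remains to treat $|x|\le t^{49/50}$. By Proposition \ref{P:regular} and the Borel--Cantelli lemma, the configuration is almost surely $R$-regular at $0$ for all but finitely many $R$. Choose $R$ with $t\le R<2t$. For large $t$, Theorem \ref{T:local} applies to the pair $(0,x)$. Since $\log(t/|x|)\ge\frac1{50}\log t$, we have $K^2\le C\log^A(t/|x|)$.
\end{proof}

\subsection{Proofs of the Corollaries}
We use the following bound of Davies \cite{Dav2}, whose proof is recalled in Section \ref{S:twisted}. For all $x,y\in\CC$ and $t>0$,
\begin{equation}\label{E:davies}
q_t(x,y)\le\exp\Big(-\frac r4\min\Big\{1,\frac rt\Big\}\Big),\qquad r=|x-y|.
\end{equation}
We also use that, by the ergodic theorem, almost surely $a^{-d}|\CC\cap aU|\to\PP(0\in\CC)|U|$ as $a\to\infty$, for every ball $U\subset\R^d$.

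\begin{proof}[Proof of Corollary \ref{C:gauss}]
The term $|x|/\sqrt t$ is at most $\delta|x|^2/t+1/\delta$ for any $\delta>0$. The quartic terms are at most $(|x|^2/t)\,C\lambda^2\log^A(1/\lambda)$, and the last factor tends to zero with $\lambda=|x|/t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:mdp}]
Let $F$ be a closed set at distance $\rho$ from the origin, and fix a small $\varepsilon>0$. Summing the upper bound of Corollary \ref{C:gauss} over $\rho a_t\le|x|\le c_\varepsilon t$ gives at most $C'_\varepsilon\exp(-(1-2\varepsilon)\rho^2a_t^2/(2\sigma^2t))$. By \eqref{E:davies}, the event $|X_t|>c_\varepsilon t$ has probability exponentially small in $t$. This is negligible because $a_t^2/t=o(t)$, and the upper bound follows.

For the lower bound, let $U$ be the ball of radius $\delta$ around $v$. For large $t$, the set $a_tU$ contains at least $t^{d/2}$ points of $\CC$. Corollary \ref{C:gauss} gives $P_0(X_t\in a_tU)\ge c_\varepsilon\exp(-(1+\varepsilon)(|v|+\delta)^2a_t^2/(2\sigma^2t))$. Let $\varepsilon,\delta\to0$.
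\end{proof}

\begin{proof}[Proof of Corollary \ref{C:rate}]
By Varadhan's lemma, $n^{-1}\log E_0e^{\eta\cdot Y_n}$ converges to the Legendre transform $I^*(\eta)$. The walk $X$ is $Y$ evaluated at an independent Poisson process, so
\[
\lim_{t\to\infty}t^{-1}\log E_0e^{\eta\cdot X_t}=e^{I^*(\eta)}-1.
\]
We estimate this limit for small $\eta$. Retaining one point of $\CC$ within $o(t)$ of $\sigma^2\eta t$, Theorem \ref{T:main} bounds it below by $\sigma^2|\eta|^2/2$. For the upper bound, fix a small $c_1>0$. By \eqref{E:davies}, the points with $|x|>c_1t$ contribute $o(1)$ to $E_0e^{\eta\cdot X_t}$. Theorem \ref{T:main} therefore bounds the limit above by
\[
\sup_{|v|\le c_1}\Big(\eta\cdot v-\frac{|v|^2}{2\sigma^2}+C|v|^4\log^A\frac1{|v|}\Big).
\]
The expression in parentheses is negative unless $|v|\le C|\eta|$. Hence
\[
I^*(\eta)=\tfrac12\sigma^2|\eta|^2+O\big(|\eta|^4\log^A(1/|\eta|)\big).
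\]
Finally, $I(v)=\sup_\eta(\eta\cdot v-I^*(\eta))$. For small $v$, this concave function of $\eta$ vanishes at $0$ and is negative on a sphere $|\eta|=C|v|$. The supremum is attained inside that sphere, and the claim follows.
\end{proof}

\section{Relative Error Estimates}\label{S:relative}

This section proves Theorem \ref{T:local}. The configuration is fixed and $R$ is large.

\subsection{(Deterministic) Assumptions}\label{S:det}
Let $Q=[-16R,16R)^d\cap\Z^d$. Its \emph{dyadic cubes} are $Q$ itself and the cubes obtained from it by repeated bisection. The configuration is \emph{$R$-regular at $0$} if the following hold.
\begin{enumerate}
\item[(A1)] For a suitable choice of the additive constant, $|\phi|\le\ell$ on $\CC\cap B_{20R}$.
\item[(A2)] $S_x\le\ell$ for all $x\in\CC\cap B_{20R}$.
\item[(A3)] Every site of $B_{20R}$ is within distance $\ell$ of $\CC$, and every finite cluster meeting $B_{20R}$ has diameter at most $\ell$.
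\item[(A4)] Every dyadic cube $\square$ of side $\varrho$ satisfies $\big|\sum_{\square\cap\CC}mH\big|\le\ell\varrho^{d-1}$.
\end{enumerate}
Regularity at other sites is defined by translation. For the rest of the section we assume (A1)--(A4) and put $D=\CC\cap B_{4R}$. By (A1), $|\nabla\psi|\le3\ell$ on all edges meeting $D$.

\subsection{Cube Decomposition}
Call a function $h:D\to\R$ \emph{$\kappa$-small} if
\[
|\langle h,f\rangle|\le\kappa\|\nabla f\|_1\qquad\text{for all $f$ supported in $D$.}
\]
Cauchy--Schwarz gives $\|\nabla(u^2)\|_1\le\sqrt2\,\En(u)^{1/2}\|u\|$. So a $\kappa$-small function satisfies
\begin{equation}\label{E:form}
\gamma\langle hu,u\rangle\le\En(u)+\tfrac12\gamma^2\kappa^2\|u\|^2
\end{equation}
for every $\gamma\in\R$ and every $u$ supported in $D$. Note that the volume of $D$ does not appear in \eqref{E:form}.

If $F$ is antisymmetric and $|F|\le\kappa$ on the edges meeting $D$, then $\Av F$ is $\kappa$-small, because $\langle\Av F,f\rangle=-\sum_eF\,\nabla f$. The main example is the following.

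\begin{theorem}\label{T:relative}
For unit vectors $\xi$ and $\xi'$, the function $\xi\cdot H\xi'$ is $K$-small.
\end{theorem}

\begin{proof}
\textit{Step 1 (Extension).} For $x\in Q$, let $\pi(x)$ be a nearest point of $\CC$. Let $x,x'\in Q$ be lattice neighbors. By (A3), $|\pi(x)-\pi(x')|\le3\ell$, so (A2) and (I2) give $q_{\ell^2}(\pi(x),\pi(x'))\ge c\ell^{-d}$. This exceeds the probability that the walk makes $3\ell^2$ or more jumps by time $\ell^2$. Hence $\pi(x)$ and $\pi(x')$ are joined by a simple open path of length at most $3\ell^2$. Any given edge lies on at most $C\ell^{2d}$ of these paths.

Let $f$ be supported in $D$ and set $g=f\circ\pi$. Then $g=f$ on $\CC\cap Q$, and $g$ vanishes outside $B_{5R}$. Write $V(\square)$ for the sum of $|\nabla g|$ over all lattice edges in $\square$, open or not. The paths above show that
\begin{equation}\label{E:extension}
V(Q)\le C\ell^{2d}\|\nabla f\|_1.
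\end{equation}

\textit{Step 2 (Relative error on one cube).} Let $h=m\,(\xi\cdot H\xi')\one_\CC$, and let $g_\square$ be the average of $g$ over $\square$. Let $\square$ be a dyadic cube of side $\varrho\ge2$, and let $\square'$ range over its $2^d$ children. By (A4) and the $\ell^1$ Poincar\'e inequality on $\square$,
\begin{equation}\label{E:onecube}
\Big|\sum_{\square'}(g_{\square'}-g_\square)\sum_{x\in\square'}h(x)\Big|\le C\ell\varrho^{d-1}\cdot\varrho^{-d}\sum_{x\in\square}|g(x)-g_\square|\le C\ell\,V(\square).
\end{equation}

\textit{Step 3 (Summation).} By telescoping, $\sum_Qhg$ equals $g_Q\sum_Qh$ plus the sum, over all dyadic cubes of side at least $2$, of the expressions estimated in \eqref{E:onecube}. The cubes of one size are disjoint, so they contribute at most $C\ell V(Q)$ in total. There are at most $C\log R\le C\ell$ sizes. Since $g$ vanishes near the boundary of $Q$, we have $|g_Q|\le CR^{1-d}V(Q)$, and (A4) gives $|g_Q\sum_Qh|\le C\ell V(Q)$. With \eqref{E:extension}, we obtain
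\[
|\langle\xi\cdot H\xi',f\rangle|\le C\ell^{2d+2}\|\nabla f\|_1\le K\|\nabla f\|_1.\qedhere
\]
\end{proof}

\subsection{The Twisted Semigroup}\label{S:twisted}
Let $P^D_t$ and $q^D_t$ be the semigroup and the kernel of the walk killed on leaving $D$. For $\beta\ge0$, set
\[
\Lambda(\beta)=\tfrac12\sigma^2\beta^2+K^2\beta^4.
\]

\begin{prop}\label{P:twist}
If $|\eta|\le1/K$, the operator $e^{\eta\cdot x}P_t^De^{-\eta\cdot x}$ has norm at most $2e^{t\Lambda(|\eta|)}$ on $\ell^2(D,m)$. In particular,
\begin{equation}\label{E:pointwise}
q_t^D(x,y)\le2\exp\big(t\Lambda(|\eta|)-\eta\cdot(y-x)\big).
\end{equation}
\end{prop}

\begin{proof}
For any function $\Phi$ and any finitely supported $u$,
\begin{equation}\label{E:twist}
\begin{aligned}
\langle u,e^\Phi L(e^{-\Phi}u)\rangle&=-\En(u)+2\sum_{e=\{x,y\}}(\cosh\nabla\Phi-1)\,u(x)u(y)\\
&\le-\En(u)+\big\langle\Av(\cosh\nabla\Phi-1)\,u,u\big\rangle.
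\end{aligned}
\end{equation}
Take $\Phi=\eta\cdot\psi$ and $u$ supported in $D$. Since $|\nabla\Phi|\le3\ell/K$ is small, on $D$ we have
\[
\Av(\cosh\nabla\Phi-1)\le\tfrac12\sigma^2|\eta|^2+\tfrac12\,\eta\cdot H\eta+C\ell^4|\eta|^4.
\]
By Theorem \ref{T:relative} and \eqref{E:form} with $\gamma=|\eta|^2/2$, the right side of \eqref{E:twist} is at most $\Lambda(|\eta|)\|u\|^2$. Therefore $\|e^\Phi P^D_te^{-\Phi}\|\le e^{t\Lambda(|\eta|)}$. Replacing $\psi$ by $x$ costs a factor at most $e^{2\ell/K}\le2$. Testing against point masses and using $m\ge1$ gives \eqref{E:pointwise}.
\end{proof}

The same computation with $\Phi=\eta\cdot x$ and $|\eta|\le1$ needs no regularity. It gives $q_t(x,y)\le\exp(t|\eta|^2-\eta\cdot(y-x))$ on all of $\CC$. Taking $\eta$ parallel to $y-x$, of length $\min\{1,r/(2t)\}$, yields \eqref{E:davies}.

Section \ref{S:rare} uses Proposition \ref{P:twist} in the following form. Let
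\[
T=\inf\{t:|X_t-X_0|\ge R\},\qquad\mu(\beta)=\tfrac12\sigma^2\beta^2+2K^2\beta^4.
\]

\begin{lemma}\label{L:exit}
For every site $x\in B_R$ and every $\beta\in[1/R,1/K]$,
\begin{equation}\label{E:exit}
E_x\big[e^{-\mu(\beta)T}\big]\le R^{d+5}e^{-\beta R}.
\end{equation}
\end{lemma}

\begin{proof}
If $x\notin\CC$, then $T=\infty$ by (A3). Otherwise the walk remains in $D$ until time $T$, and it makes its last jump from a site $y$ with $R-1\le|y-x|<R$. The density of $T$ at time $t$ is thus at most $2d\sum_yq^D_t(x,y)$, summed over these sites. Apply \eqref{E:pointwise} to each $y$, with $\eta=\beta(y-x)/|y-x|$. Since $\mu(\beta)-\Lambda(\beta)\ge\beta^4\ge R^{-4}$, integration in $t$ gives the bound $CR^{d+4}e^{-\beta R}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:local}: Upper Bound}
Take $z=0$ and let $C_1=2+2\sigma^2$. If $r\le C_1\sqrt t$, both inequalities of the theorem follow from (I2) and (A2). From now on we assume $r>C_1\sqrt t$.

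Put $\eta=(y-x)/(\sigma^2t)$ and $s=|\eta|^{-2}$. Then $|\eta|\le1/K$ and $\ell\le s\le t/2$. For $w\in\{x,y\}$, we claim that
\begin{equation}\label{E:ends}
\sum_{w'\in\CC}m(w')\,e^{2|\eta||w'-w|}\,q_s(w,w')^2\le Cs^{-d/2}.
\end{equation}
The terms with $|w'-w|_1\le s$ are handled by (I2), since $|\eta|=s^{-1/2}$. For the other terms, \eqref{E:davies} gives $q_s(w,w')\le e^{-c|w'-w|}$. As $|\eta|$ is small, they sum to at most $Ce^{-cs}$.

Now write $q^D_t(x,y)=\langle q^D_s(\cdot,y),P^D_{t-2s}\,q^D_s(\cdot,x)\rangle$ and insert the weights $e^{\pm\eta\cdot}$. Proposition \ref{P:twist} and \eqref{E:ends} give
\[
q_t^D(x,y)\le C|\eta|^de^{t\Lambda(|\eta|)-\eta\cdot(y-x)}\le C|\eta|^d\exp\Big(-\frac{r^2}{2\sigma^2t}+CK^2\frac{r^4}{t^3}\Big).
\]
Here $|\eta|^d\le Ct^{-d/2}e^{r/\sqrt t}$. To leave $D$, the walk must jump at least $3R$ times, so $q_t(x,y)-q_t^D(x,y)\le e^{-R}$. Since $r^2/t\le R/K^4$, this is at most $t^{-d/2}e^{-r^2/(2\sigma^2t)}$. The upper bound follows. \qed

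\subsection{Proof of Theorem \ref{T:local}: Lower Bound}
We still assume $r>C_1\sqrt t$, and now put
\[
s=\frac{t^{3/2}}r\le\frac t2,\qquad t'=t-s,\qquad\eta=\frac{y-x}{\sigma^2t'}.
\]
Then $|\eta|\le C/K^2$. We steer the walk close to $y$ by time $t'$ and use (I2) for the remaining time $s$.

On oriented open edges, define the antisymmetric functions
\[
a=\eta\cdot\nabla\psi,\qquad b=\arsinh a,\qquad\text{so that}\quad e^b=a+\sqrt{1+a^2}.
\]
On edges meeting $D$ we have $|b|\le|a|\le3\ell|\eta|$, which is small. Let $\widetilde P_x$ be the law of the chain that jumps from $w$ to $w'\sim w$ at rate $e^{b(w,w')}/m(w)$, stopped at the exit time $T_D$ from $D$. Its generator is $\widetilde Lu=\Av(e^b\nabla u)$. The rates are chosen so that the net current $e^b-e^{-b}=2a$ is divergence free. This makes the relative error estimate available for the new chain.

\begin{lemma}\label{L:additive}
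If $h$ is $\kappa$-small with $\kappa>0$, then
\[
\widetilde P_x\Big(T_D>t',\ \Big|\int_0^{t'}h(X_v)\,dv\Big|>\kappa\ell\sqrt{t'}\Big)\le\frac1R.
\]
\end{lemma}

\begin{proof}
For $u$ supported in $D$, combining the two orientations of each edge gives
\[
\langle u,\widetilde Lu\rangle=-\sum_e\cosh b\,|\nabla u|^2+\sum_ea\,\nabla(u^2)\le-\En(u).
\]
The second sum vanishes because $\psi$ is harmonic. By \eqref{E:form}, $\langle u,(\widetilde L+\gamma h)u\rangle\le\frac12\gamma^2\kappa^2\|u\|^2$. The Feynman--Kac formula then gives
\[
\widetilde E_x\Big[e^{\gamma\int_0^{t'}h(X_v)\,dv};\ T_D>t'\Big]\le\|\one_D\|\,e^{t'\gamma^2\kappa^2/2}.
\]
Take $\gamma=\pm\ell/(\kappa\sqrt{t'})$. Markov's inequality bounds the probability by $CR^{d/2}e^{-\ell^2/2}\le1/R$.
\end{proof}

In the three steps below, $\int h$ stands for $\int_0^{t'}h(X_v)\,dv$.

\textit{Step 1 (A typical event).} Define
\[
h_1=\Av\big((\sqrt{1+a^2}-1)\nabla\psi\big),\qquad h_2=\Av(b\cosh b-\sinh b).
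\]
Both are averages of antisymmetric functions, bounded by $C|\eta|^2\ell^3$ and $C|\eta|^3\ell^3$ respectively. So the components of $h_1$ are $|\eta|K$-small and $h_2$ is $|\eta|^2K$-small. The entries of $H$ are $K$-small by Theorem \ref{T:relative}. The total jump rate is at most $e^{\max|b|}\le1.1$, so $\widetilde P_x(T_D\le t')\le e^{-cR}$.

Note that $|\eta|K\ell\le C\ell/K$ and $K\ell/\sqrt t\le\ell/K$ are both small. By Lemma \ref{L:additive}, with $\widetilde P_x$-probability at least $3/4$ we have $T_D>t'$ and
\begin{equation}\label{E:typical}
\Big|\int H\Big|\le\min\Big\{\frac{\sigma^2t'}2,\frac{\sqrt t}{|\eta|}\Big\},\qquad\Big|\int h_1\Big|\le\sqrt t,\qquad\Big|\int h_2\Big|\le|\eta|\sqrt t.
\end{equation}

Consider the $\widetilde P_x$-martingales, stopped at $T_D$, whose values at time $t'<T_D$ are
\[
M=\psi(X_{t'})-\psi(x)-\int\Av(e^b\nabla\psi),\qquad N=\sum_{\text{jumps}}b-\int\Av(be^b).
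\]
The predictable bracket of $M$ has trace $\int\Av(e^b|\nabla\psi|^2)\le2\int(d\sigma^2+\operatorname{tr}H)$. On the event \eqref{E:typical} this is at most $C_2t$, for a constant $C_2$. The bracket of $N$ is at most $|\eta|^2$ times this trace, at all times. Stop both martingales when the trace reaches $2C_2t$, and apply Chebyshev's inequality. We obtain an event $G$ with $\widetilde P_x(G)\ge1/2$ on which $T_D>t'$, the bounds \eqref{E:typical} hold, and
\[
|M|\le C\sqrt t,\qquad|N|\le C|\eta|\sqrt t.
\]

\textit{Step 2 (Endpoint and likelihood).} Since $\Av\nabla\psi=0$,
\[
\Av(e^b\nabla\psi)=\Av(a\nabla\psi)+h_1=\sigma^2\eta+H\eta+h_1.
\]
Recall that $\sigma^2\eta t'=y-x$ and $|\phi|\le\ell\le\sqrt t$. It follows that $|X_{t'}-y|\le C\sqrt t$ on $G$.

On $\{T_D>t'\}$, the likelihood ratio of the paths up to time $t'$ satisfies
\[
\log\frac{d\widetilde P_x}{dP_x}=\sum_{\text{jumps}}b-\int\Av(e^b-1)=N+\int\Av(be^b-e^b+1).
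\]
The odd part of $be^b-e^b+1$ is $b\cosh b-\sinh b$, which produces $\int h_2$. For small $a$, the even part is
\[
a\arsinh a-\sqrt{1+a^2}+1=\frac{a^2}2-\frac{a^4}{24}+O(a^6)\le\frac{a^2}2-\frac{a^4}{48}.
\]
By \eqref{E:typical}, $\int\Av(a^2)=\sigma^2|\eta|^2t'+\eta\cdot(\int H)\eta$ lies between $\sigma^2|\eta|^2t'/2$ and $\sigma^2|\eta|^2t'+|\eta|\sqrt t$. Jensen's inequality gives $\int\Av(a^4)\ge(\int\Av(a^2))^2/t'\ge c|\eta|^4t$. Hence, on $G$,
\[
\log\frac{d\widetilde P_x}{dP_x}\le\frac{r^2}{2\sigma^2t'}-c\,\frac{r^4}{t^3}+C\frac r{\sqrt t}.
\]
Moreover, $r^2/t'\le r^2/t+2r^2s/t^2=r^2/t+2r/\sqrt t$. We conclude that
\begin{equation}\label{E:near}
P_x\big(|X_{t'}-y|\le C\sqrt t\big)\ge\frac12\exp\Big(-\frac{r^2}{2\sigma^2t}+c\,\frac{r^4}{t^3}-C\frac r{\sqrt t}\Big).
\end{equation}

\textit{Step 3 (Conclusion).} We have $s\ge K^2\sqrt t$ and $S_y\le\ell\le s$. So (I2) applies to every $w\in\CC$ with $|w-y|\le C\sqrt t$, and gives
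\[
q_s(w,y)\ge cs^{-d/2}e^{-Ct/s}\ge ct^{-d/2}e^{-Cr/\sqrt t}.
\]
Since $q_t(x,y)=E_x[q_s(X_{t'},y)]$, the lower bound follows from \eqref{E:near}. \qed

\section{Averaging}\label{S:averaging}

This section proves Proposition \ref{P:regular}. Put $n=(\log R)^{2/\alpha+3}$, and choose $A_0$ so that $\ell=n^{2d+1}$. Call an event \emph{very likely} if its complement has probability at most $C\exp(-c\log^2R)$. An intersection of polynomially many (in $R$) such events is again very likely.

\textit{Step 1 (The first three conditions).} Let $E$ be the event that (A1)--(A3) hold with $n$ in place of $\ell$. We claim that $E$ is very likely. For (A1) and (A2), this follows from (I3), (I2) and a union bound. By (I1), it is very likely that all finite clusters meeting $B_{21R}$ have diameter at most $\log^2R$.

Since $n\ge\log^5R$, a ball of radius $n$ contains at least $\log^2R$ sites at mutual distance more than $3\log^2R$. Each of them, independently and with probability at least $\PP(0\in\CC)$, lies in a cluster of diameter greater than $\log^2R$. So it is very likely that every such ball centered in $B_{20R}$ meets $\CC$. This proves the claim.

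\textit{Step 2 (A local approximation).} Fix a dyadic cube $\square$ of side $\varrho$ and a unit vector $\xi$. We need to estimate the mean-zero variable
\[
W=\sum_{\square\cap\CC}m\,\xi\cdot H\xi.
\]
We approximate it by $Z=2\nu-\sigma^2\nu'$, where
\begin{align*}
\nu&=\min\Big\{\sum_{\text{open }e\subset\square}|\nabla v|^2\ :\ v:\square\to\R,\ |v(x)-\xi\cdot x|\le n\text{ for all }x\in\square\Big\},\\
\nu'&=\sum_{x\in\square}m(x)\,\one\{\text{the cluster of $x$ has diameter greater than }n\}.
\end{align*}

Suppose that $E$ occurs. Then $\nu'=\sum_{\square\cap\CC}m$. Let $v_0=\xi\cdot\psi$ on $\CC$. On each finite cluster, let $v_0$ be the constant $\xi\cdot x_0$, for some site $x_0$ of that cluster. Then $v_0$ is admissible for $\nu$ and harmonic on every cluster. Its energy $\nu_0$ is the sum of $|\xi\cdot\nabla\psi|^2$ over the edges of $\CC$ in $\square$. For any admissible $v$,
\[
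\sum_{\text{open }e\subset\square}|\nabla v|^2\ge\nu_0+2\sum_{\text{open }e\subset\square}\nabla v_0\,\nabla(v-v_0)\ge\nu_0-Cn^2\varrho^{d-1}.
\]
Indeed, after summation by parts only the boundary sites of $\square$ contribute to the cross term, and there $|\nabla v_0|$ and $|v-v_0|$ are at most $Cn$. Thus $|\nu-\nu_0|\le Cn^2\varrho^{d-1}$. The variable $W$ differs from $2\nu_0-\sigma^2\nu'$ only by the contribution of the edges leaving $\square$. Therefore
\begin{equation}\label{E:WZ}
|W-Z|\le Cn^2\varrho^{d-1}\qquad\text{on }E.
\end{equation}

\textit{Step 3 (Concentration).} We always have $|Z|\le C\varrho^d$, because $v=\xi\cdot x$ is admissible. By (I3), $\EE W^2\le C\varrho^{2d}$. Since $\EE W=0$ and $\varrho\le32R$, estimate \eqref{E:WZ} gives
\[
|\EE Z|\le Cn^2\varrho^{d-1}+C\varrho^d\,\PP(E^c)^{1/2}\le Cn^2\varrho^{d-1}.
\]
The variable $Z$ depends on at most $Cn^d\varrho^d$ edges. Changing one edge changes $\nu$ by at most $(2n+1)^2$ and $\nu'$ by at most $Cn^d$. By the bounded differences inequality \cite{McD}, it is very likely that
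\[
|Z-\EE Z|\le n^{3d/2}\varrho^{d/2}\log R.
\]
As $d\ge2$, we have $\varrho^{d/2}\le\varrho^{d-1}$. So it is very likely that $|W|\le n^{2d}\varrho^{d-1}$. Apply this to all dyadic cubes and to the vectors $e_i$ and $(e_i+e_j)/\sqrt2$, $i\ne j$. Polarization gives (A4). \qed

\section{Rare Events}\label{S:rare}

We now prove Theorems \ref{T:upper} and \ref{T:lower}. Let $(t,x)$ satisfy \eqref{E:window}, and choose $R$ with
\[
\lambda^{-8}\le R<2\lambda^{-8}.
\]
Taking $c_0$ small makes $R$ large. For large $t$,
\begin{equation}\label{E:scales}
R\le t^{1/6},\qquad|x|\ge t^{49/50},\qquad t\lambda^4\ge t^{23/25},\qquad K^2\le C\log^A(1/\lambda).
\end{equation}
The scale $R$ now depends only on $\lambda$, so the walk can reach many irregular boxes. In the rest we sum errors over blocks of size $R$. Each is small relative to the cost of crossing that block.

\subsection{Sparsity of Bad Blocks}
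For $z\in\Z^d$, call the block $Rz+[0,R)^d$ \emph{good} if \eqref{E:exit} holds for every site of the block and every $\beta\in[1/R,1/K]$. Otherwise call it \emph{bad}. We identify blocks with their indices $z$. By Lemma \ref{L:exit}, a block is bad with probability at most $\varepsilon_R$.

Unlike regularity, goodness depends only on the edges within distance $R+1$ of the block. So distinct blocks whose indices are congruent modulo $5$ are independent.

\begin{lemma}\label{L:animal}
Almost surely there is an $n_0$ such that, for all large $R$, every finite connected set $\Gamma\subset\Z^d$ with $0\in\Gamma$ and $|\Gamma|\ge\max\{n_0,R^2\}$ contains at most $|\Gamma|/R$ bad blocks.
\end{lemma}

\begin{proof}
Suppose that $|\Gamma|=n$ and that $\Gamma$ contains more than $n/R$ bad blocks. Then $k=\lceil n/(5^dR)\rceil$ of them are congruent modulo $5$. List them as $z_1,\dots,z_k$ in the order of a depth-first traversal of a spanning tree of $\Gamma$ started at $z_0=0$. Then $\sum_i|z_i-z_{i-1}|_1\le2n$. The number of sequences with this property is at most
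\[
e^{2k}\Big(\sum_{z\in\Z^d}e^{-k|z|_1/n}\Big)^k\le\big(C(n/k)^d\big)^k\le(CR^d)^k.
\]
By Proposition \ref{P:regular}, such a $\Gamma$ exists with probability at most $(CR^d\varepsilon_R)^k\le\exp(-n/(5^dR))$. This is summable over large $R$ and $n\ge R^2$. By the Borel--Cantelli lemma, only finitely many pairs $(R,n)$ are exceptional.
\end{proof}

\subsection{Proof of Theorem \ref{T:upper}}
Let $T_0=0$ and $T_{k+1}=\inf\{v>T_k:|X_v-X_{T_k}|\ge R\}$. The $k$th \emph{step} is the part of the path from $T_k$ to $T_{k+1}$. It is \emph{good} if $X_{T_k}$ lies in a good block.

\textit{Step 1 (Counting good steps).} Consider a path with $X_0=0$ and $X_t=x$. Suppose that it completes $j$ steps by time $t$, of which $n_g$ are good. Let $n_b$ be the number of \emph{distinct} bad blocks in which one of these $j$ steps starts.

The set $\Gamma$ of blocks visited up to time $t$ is connected and contains $0$. Every block of $\Gamma$ is within $\ell^\infty$ distance $2$ of the block of some $X_{T_k}$ with $k\le j$. Hence $|\Gamma|\le5^d(n_g+n_b+1)$. On the other hand, $|\Gamma|\ge c|x|/R$, which by \eqref{E:scales} exceeds $\max\{n_0,R^2\}$ for large $t$. Lemma \ref{L:animal} gives $n_b\le|\Gamma|/R$, and so
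\[
n_b\le C(n_g+1)/R.
\]

The intervals with endpoints $|X_{T_k}|$ and $|X_{T_{k+1}}|$, for $k<j$, cover $[0,|x|-R]$. Each has length at most $R+1$. All those that come from a single bad block lie in one interval of length $CR$. Therefore
\[
|x|-R\le(R+1)n_g+CRn_b\le(R+C)(n_g+1),
\]
and $n_g\ge g_0:=|x|/(R+C)-2$.

\textit{Step 2 (The cost of the good steps).} Take $\beta=\lambda/\sigma^2$. If $c_0$ is small, then $\beta\in[1/R,1/K]$ and $R^{d+5}e^{-\beta R}\le1$. By Step 1, on $\{X_t=x\}$ the first $\lceil g_0\rceil$ good steps have total duration at most $t$. The strong Markov property and \eqref{E:exit} give
\[
P_0(X_t=x)\le e^{\mu(\beta)t}\big(R^{d+5}e^{-\beta R}\big)^{g_0}.
\]
Since $\mu(\beta)t-\beta|x|=-|x|^2/(2\sigma^2t)+2K^2\beta^4t$, it follows that
\[
\Delta_t(0,x)\le CK^2t\lambda^4+C\Big(\frac{t\lambda^2}R+\lambda R+\frac{t\lambda\log R}R+\log t\Big).
\]
By the choice of $R$ and \eqref{E:scales}, each term in parentheses is at most $t\lambda^4$. \qed

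\subsection{Proof of Theorem \ref{T:lower}}
For the lower bound we may choose the route, so it is enough that irregular sites have small density.

\begin{lemma}\label{L:density}
Almost surely there is an $N_0$ such that, for all large $R$ and all $N\ge N_0$, the proportion of sites of $B_N$ at which the configuration is not $R$-regular is at most $R^{-d-1}$.
\end{lemma}

\begin{proof}
By the maximal ergodic inequality for $\Z^d$ actions, the proportion exceeds $R^{-d-1}$ for some $N$ with probability at most $CR^{d+1}\varepsilon_R$. This is summable in $R$. So almost surely the bound holds for all $N$, except for finitely many $R$. For each of these, the proportion converges to $\varepsilon_R<R^{-d-1}$ by the ergodic theorem.
\end{proof}

\textit{Step 1 (Choice of a route).} Let $n=\lceil t/R\rceil$ and $\tau=t/n\in[R/2,R]$. For $0\le k\le n$, let $z_k$ be a lattice point nearest to $kx/n$. For large $t$, apply Lemma \ref{L:density} with $N=\lceil3|x|\rceil$. For each $k$, the configuration is $R$-regular at $z_k+w$ for all but a proportion $C/R$ of the shifts $w\in B_{|x|/R}$. Averaging over $w$, we find one shift for which at most $Cn/R$ of the points $z_k+w$ are irregular.

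Call $k$ \emph{usable} if $n/R\le k\le n-n/R$ and the configuration is $R$-regular at $z_k+w$. Since $n\ge R$, at most $Cn/R$ indices are not usable. For each usable $k$, choose $x_k\in\CC$ within distance $\ell$ of $z_k+w$, as (A3) allows.

We require the walk to be at $x_k$ at time $k\tau$ for every usable $k$, and at $x$ at time $t$. This cuts $[0,t]$ into legs. By the Chapman--Kolmogorov equation and $m\ge1$, the kernel $q_t(0,x)$ is at least the product of the kernels of the legs. Call a leg \emph{short} if it joins $x_k$ to $x_{k+1}$, and \emph{long} otherwise. The long legs have total duration at most $Ct/R$.

\textit{Step 2 (Short legs).} Here $|x_{k+1}-x_k|=\lambda\tau+O(\ell)$ and $\lambda\le(2/R)^{1/8}$. So Theorem \ref{T:local} applies at $z_k+w$, and gives
\[
\log q_\tau(x_k,x_{k+1})\ge-\frac{\lambda^2\tau}{2\sigma^2}+c\lambda^4\tau-C\big(\ell+\lambda\sqrt\tau\big).
\]
We have $\lambda^4\tau\ge\lambda^{-4}/2$, whereas $\ell+\lambda\sqrt\tau\le C\lambda^{-3}$. For small $c_0$, the last term is absorbed by halving $c$.

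\textit{Step 3 (Long legs).} Consider a long leg of duration $s\ge\tau$. If it is the first or the last leg, then $s\ge t/R$, and hence $|w|_1\le d\lambda s$. In every case, its endpoints are at $\ell^1$ distance at most $C(\lambda s+\ell)\le s$. Its starting point $y$ satisfies $S_y\le s$. For $y=x_k$ this follows from (A2), and for $y=0$ it holds once $t^{5/6}\ge S_0$. By (I2), the kernel of this leg is at least $e^{-Cs}$.

Multiplying over all legs, and using $1/R\le\lambda^8$, we obtain
\[
\log q_t(0,x)\ge-\frac{\lambda^2t}{2\sigma^2}+c\lambda^4t-\frac{Ct}R\ge-\frac{|x|^2}{2\sigma^2t}+\frac c2\,\lambda^4t.
\]
Since $t\ge1$, this proves the theorem. \qed

\end{document}
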